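# The possible orders of Cichoń's diagram

Claude

*Autonomous unpublished manuscript*

**Abstract.** The inequalities of Cichoń's diagram allow 61 strict orders of $\operatorname{cov}(\mathcal N)$, $\operatorname{non}(\mathcal N)$, $\operatorname{cov}(\mathcal M)$, $\operatorname{non}(\mathcal M)$, $\mathfrak b$ and $\mathfrak d$. Two were known to be consistent. We prove that exactly 59 are consistent with ZFC, and that exactly 57 are consistent with $\mathfrak c<\aleph_\omega$. The same construction gives a model of $\operatorname{cf}(\operatorname{cov}(\mathcal M))<\operatorname{add}(\mathcal M)$, answering a 1995 question of Bartoszyński and Judah. No large cardinals are used.

## 1. Introduction

Let $\mathcal M$ and $\mathcal N$ be the meager and null ideals. Among the ten entries of Cichoń's diagram, $\operatorname{add}(\mathcal N)$ is the least and $\operatorname{cof}(\mathcal N)$ is the greatest. Two others are determined by $\operatorname{add}(\mathcal M)=\min(\mathfrak b,\operatorname{cov}(\mathcal M))$ and $\operatorname{cof}(\mathcal M)=\max(\mathfrak d,\operatorname{non}(\mathcal M))$. We call the remaining six the *middle cardinals*. The diagram relates them by

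$$\operatorname{cov}(\mathcal N)\le\operatorname{non}(\mathcal M)\ge\mathfrak b\le\mathfrak d\ge\operatorname{cov}(\mathcal M)\le\operatorname{non}(\mathcal N).\tag{0}$$

There are 61 strict linear orders compatible with (0). Four have $\operatorname{non}(\mathcal M)<\operatorname{cov}(\mathcal M)$, and 57 have the reverse inequality.

### Previous results

Every assignment of $\aleph_1$ and $\aleph_2$ that respects the diagram is consistent [BJ, Chapter 7]. Goldstern, Kellner and Shelah [GKS] separated all independent entries from each other and from $\aleph_1$ and $\mathfrak c$ ("Cichoń's maximum"). Kellner, Shelah and Tănasie [KST] obtained a second order. Goldstern, Kellner, Mejía and Shelah made the values flexible [GKMS1] and removed the large cardinals [GKMS2].

Both known orders have $\operatorname{non}(\mathcal M)<\operatorname{cov}(\mathcal M)$. The other 59 are posed as open configurations of Cichoń's maximum in [GKMS2] and [CM]. To my knowledge, none of them had been decided even for the six middle cardinals alone.

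Finite support iterations add Cohen reals at limit stages, which is the obstacle to $\operatorname{cov}(\mathcal M)<\operatorname{non}(\mathcal M)$. On that side, creature forcing gives five values with $\mathfrak d=\aleph_1$ [FGKS]. Brendle's shattered iterations give $\aleph_1<\operatorname{cov}(\mathcal M)=\operatorname{non}(\mathcal N)<\operatorname{cov}(\mathcal N)=\operatorname{non}(\mathcal M)$ [Br].

### New results

First, the diagram is not a complete list of constraints.

**Theorem A (ZFC).**

1. If $\operatorname{non}(\mathcal N)<\mathfrak b$, then $\operatorname{cov}(\mathcal M)\le\operatorname{cov}(\mathcal N)$.
2. If $\mathfrak d<\operatorname{cov}(\mathcal N)$, then $\operatorname{non}(\mathcal N)\le\operatorname{cf}([\operatorname{non}(\mathcal M)]^{\le\mathfrak d},\subseteq)$. If also $\operatorname{non}(\mathcal M)<\aleph_\omega$, then $\operatorname{non}(\mathcal N)\le\operatorname{non}(\mathcal M)$.

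This follows quickly from known facts, but it excludes only configurations with at least three distinct values. The main work is the converse.

**Theorem B.** Let $c_{\mathcal N},n_{\mathcal N},c_{\mathcal M},n_{\mathcal M},b,d$ be regular uncountable cardinals, proposed as the values of $\operatorname{cov}(\mathcal N)$, $\operatorname{non}(\mathcal N)$, $\operatorname{cov}(\mathcal M)$, $\operatorname{non}(\mathcal M)$, $\mathfrak b$, $\mathfrak d$. Suppose they satisfy (0) and

$$\text{(I)}\quad n_{\mathcal N}<b\ \Rightarrow\ c_{\mathcal M}\le c_{\mathcal N},\qquad\qquad\text{(II)}\quad d<c_{\mathcal N}\ \Rightarrow\ n_{\mathcal N}\le n_{\mathcal M}.$$

Let $\chi=\chi^{\aleph_0}$ be at least as large as all six. Then a ccc forcing realizes these values, together with $\operatorname{add}(\mathcal N)=\aleph_1$ and $\operatorname{cof}(\mathcal N)=\mathfrak c=\chi$.

So an assignment of values $\aleph_n$, $1\le n<\omega$, to the middle cardinals is consistent if and only if it satisfies (0), (I) and (II).

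**Theorem C.** Exactly 59 of the 61 strict orders are consistent with ZFC, relative to the consistency of ZFC. The exceptions are the two orders beginning
$$\operatorname{cov}(\mathcal N)<\operatorname{cov}(\mathcal M)<\operatorname{non}(\mathcal N)<\mathfrak b.$$
Exactly 57 are consistent with $\mathfrak c<\aleph_\omega$. The further exceptions are the two orders ending
$$\mathfrak d<\operatorname{cov}(\mathcal N)<\operatorname{non}(\mathcal M)<\operatorname{non}(\mathcal N).$$
Each consistent order can be realized strictly between $\operatorname{add}(\mathcal N)$ and $\operatorname{cof}(\mathcal N)$.

**Theorem D.** In each of the following cases, a ccc forcing gives the stated values.

1. If $\kappa$ is regular uncountable and $\kappa<\lambda=\lambda^{\aleph_0}$: $\operatorname{add}(\mathcal M)=\operatorname{non}(\mathcal M)=\kappa$ and $\operatorname{cov}(\mathcal M)=\lambda$.
2. If $\kappa=\kappa^{\aleph_0}$ is infinite and $\lambda>\kappa$ is regular: $\operatorname{non}(\mathcal M)=\kappa$ and $\operatorname{cov}(\mathcal M)=\lambda$.
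3. If $\kappa$ is regular uncountable and $\kappa<\lambda=\lambda^{<\kappa}$: $\operatorname{cov}(\mathcal M)=\kappa$ and $\operatorname{non}(\mathcal M)=\lambda$.

Bartoszyński and Judah proved $\operatorname{cf}(\operatorname{cov}(\mathcal M))\ge\operatorname{add}(\mathcal N)$ and asked whether $\operatorname{cf}(\operatorname{cov}(\mathcal M))\ge\operatorname{add}(\mathcal M)$ [BJ2]. Part 1, applied under GCH with $\kappa=\aleph_2$ and $\lambda=\aleph_{\omega_1}$, shows that this is not provable. Parts 2 and 3 allow $\operatorname{non}(\mathcal M)$ to be singular. They answer the first part of [CMU, Question 12.3] and the problem stated after it.

**What is not proved.** The models for Theorems B and C have $\operatorname{add}(\mathcal N)=\aleph_1$ and $\operatorname{cof}(\mathcal N)=\mathfrak c$. I do not decide whether the new orders are also compatible with the two outer inequalities of Cichoń's maximum, $\aleph_1<\operatorname{add}(\mathcal N)$ and $\operatorname{cof}(\mathcal N)<\mathfrak c$.

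### Method

An auxiliary forcing adds a probability measure on a large product of Polish spaces. Under this measure, specified coordinates carry little information about others. The auxiliary forcing collapses cardinals, but we use it only to define a $\sigma$-ideal in the ground model: the sets forced to be null. The quotient by this ideal is ccc and gives our models.

Several ideas are borrowed. Keeping reals random over a system of partial generics is the idea behind [Br]. We add dominating reals along a partial order, following Hechler. Witnesses indexed by directed sets are used as in [GKMS2]. Listing all possibilities below a level of a rapidly growing product comes from creature forcing. The use of intersection numbers to keep $\operatorname{add}(\mathcal N)$ small is due to Kamburelis [K].

## 2. Proof of Theorem A

We use three facts from [BS, Lemma 4.1 and Theorem 1.1]. The third is due to Miller.

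* Every null set is covered by $\mathfrak d$ closed null sets.
* Every null set of size less than $\mathfrak b$ is covered by countably many closed null sets.
* A union of fewer than $\operatorname{cov}(\mathcal M)$ closed null sets is null. There is a family $\mathcal Y$ of $\operatorname{non}(\mathcal M)$ null sets such that each closed null set is contained in a member of $\mathcal Y$.

For (1), let $X$ be non-null with $|X|<\mathfrak b$. It is a union of $\operatorname{cov}(\mathcal N)$ null subsets, each covered by countably many closed null sets. So some union of $\operatorname{cov}(\mathcal N)$ closed null sets is non-null. Hence $\operatorname{cov}(\mathcal M)\le\operatorname{cov}(\mathcal N)$.

For (2), let $\mathcal F$ be cofinal in $[\mathcal Y]^{\le\mathfrak d}$. Since $\mathfrak d<\operatorname{cov}(\mathcal N)$, we can choose $x_F\notin\bigcup F$ for each $F\in\mathcal F$. Every null set is contained in some $\bigcup F$, so $\{x_F:F\in\mathcal F\}$ is non-null. The last assertion follows from $\operatorname{cf}([\aleph_n]^{\le\aleph_m})\le\aleph_n$ for $m\le n<\omega$. ∎

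## 3. Patterns

Put $K_0=1$ and define recursively

$$M_n=2^{n+1}K_n,\quad L_n=(K_nM_0\cdots M_n)^n,\quad l_n=n+L_n,\quad t_n=2^{2^{l_n}},\quad K_{n+1}=4^{n+1}t_nK_n.$$

We use reals $g$ of six types. Each type $T$ has a notion of *beating a challenge* $x$, and two associated cardinals.

| $T$ | $g(n)$ is | challenge $x$ | $g$ beats $x$ if | $\mathfrak b_T$ | $\mathfrak d_T$ |
|---|---|---|---|---|---|
| $\mathsf R$ | a bit | null subset of $2^\omega$ | $g\notin x$ | $\operatorname{cov}(\mathcal N)$ | $\operatorname{non}(\mathcal N)$ |
| $\mathsf W$ | a set of at most $L_n$ binary strings of length $l_n$ | $x\in2^\omega$ | $\exists^\infty n\ \ x{\restriction}l_n\in g(n)$ | $\operatorname{non}(\mathcal N)$ | $\operatorname{cov}(\mathcal N)$ |
| $\mathsf E$ | a natural number | $x\in\omega^\omega$ | $\forall^\infty n\ \ x(n)\ne g(n)$ | $\operatorname{non}(\mathcal M)$ | $\operatorname{cov}(\mathcal M)$ |
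| $\mathsf C$ | a set of at most $L_n$ natural numbers | $x\in\omega^\omega$ | $\exists^\infty n\ \ x(n)\in g(n)$ | $\operatorname{cov}(\mathcal M)$ | $\operatorname{non}(\mathcal M)$ |
| $\mathsf H$ | a natural number | $x\in\omega^\omega$ | $\forall^\infty n\ \ x(n)\le g(n)$ | $\mathfrak b$ | $\mathfrak d$ |
| $\mathsf U$ | a natural number | $x\in\omega^\omega$ | $\exists^\infty n\ \ x(n)<g(n)$ | $\mathfrak d$ | $\mathfrak b$ |

Null sets are coded as $\limsup C_n$, where $C_n$ is clopen of measure at most $2^{-n}$. Every alphabet in the table contains $0=\varnothing$.

If every family of fewer than $\theta$ challenges is beaten by a single real of type $T$, then $\mathfrak b_T\ge\theta$. If $\theta$ reals of type $T$ suffice to beat every challenge, then $\mathfrak d_T\le\theta$.

For $\mathsf W$, these implications hold because $L_n2^{-l_n}\le2^{-n}$, so each $g$ beats only a null set. For $\mathsf C$, use Bartoszyński's characterizations [BS, Theorem 1.2]: $\operatorname{cov}(\mathcal M)$ is the least size of a family in $\omega^\omega$ with no common infinitely often equal real, and $\operatorname{non}(\mathcal M)$ is the least size of a family containing an infinitely often equal real for every real. Partition $\omega$ into intervals $J_n$ of length $L_n$ and identify $\omega^{J_n}$ with $\omega$. Given $g$, choose $g'$ agreeing somewhere on $J_n$ with each member of $g(n)$. If $g$ beats $n\mapsto x{\restriction}J_n$, then $g'$ agrees with $x$ infinitely often. The other four types are immediate.

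**Definition.** A *pattern* consists of the following data.

* A set $I$ of *coordinates*, partitioned into sets $I_T$ according to type. Coordinates of type $\mathsf R$ or $\mathsf E$ are called *sources*.
* For each $i\in I$, a set $Z(i)$ of sources, which $i$ *sees*. A source sees exactly itself. Type $\mathsf W$ coordinates see only sources of type $\mathsf R$. Types $\mathsf U$ and $\mathsf H$ see nothing. There is no restriction for type $\mathsf C$.
* For each $h\in I_{\mathsf H}$, a set $P(h)\subseteq I$ and a family $\mathcal A(h)$ of countable subsets of $P(h)$. The relation $h'\in P(h)$ on $I_{\mathsf H}$ is well-founded and implies $P(h')\subseteq P(h)$.

In all applications before Section 8, $\mathcal A(h)$ consists of all countable subsets of $P(h)$.

For countable $D\subseteq I$, put
$$Z(D)=\bigcup_{i\in D}Z(i),\qquad \overline D=D\cup\bigcup_{h\in D\cap I_{\mathsf H}}P(h).$$
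Note that $P(h)\subseteq\overline D$ for every $h\in\overline D\cap I_{\mathsf H}$. A coordinate $i$ is *free over $D$* if it satisfies the requirement for its type:

| type of $i$ | requirement |
|---|---|
| $\mathsf R$, $\mathsf E$ | $i\notin Z(D)$ |
| $\mathsf W$ | $i\notin D$ and $D\cap I_{\mathsf R}\subseteq Z(i)$ |
| $\mathsf C$ | $i\notin\overline D$ and $Z(D)\cap\overline D\subseteq Z(i)$ |
| $\mathsf H$ | $D\in\mathcal A(i)$ |
| $\mathsf U$ | $i\notin\overline D$ |

**Theorem 3.1.** For every pattern and every $I'\subseteq I$, there is a complete Boolean algebra $\mathbb B$ of size at most $(|I'|+2)^{\aleph_0}$, adding a real $g_i$ of the type of $i$ for each $i\in I'$, with the following properties.

(a) For nonzero $A_\xi\in\mathbb B$, $\xi<\omega_1$, there are an uncountable $S\subseteq\omega_1$ and $\varepsilon>0$ such that each finite $F\subseteq S$ has a subset $F'$ with $|F'|\ge\varepsilon|F|$ and $\bigwedge_{\xi\in F'}A_\xi\ne0$. In particular, $\mathbb B$ is ccc.

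(b) For every name $\dot x$ for a challenge of type $T$, there is a countable $D\subseteq I'$ such that $g_i$ is forced to beat $\dot x$ whenever $i\in I'\cap I_T$ is free over $D$.

Thus $\mathbb B$ forces $\mathfrak b_T\ge\theta$ if any fewer than $\theta$ countable subsets of $I'$ have a common free coordinate in $I'\cap I_T$. It forces $\mathfrak d_T\le\theta$ if some $\theta$ coordinates in $I'\cap I_T$ include a free one over each countable subset of $I'$.

Sections 4–6 prove this theorem. Fix a pattern and put $I_0=I\setminus I_{\mathsf H}$.

## 4. Finite probability laws

For finitely valued random variables $X,Y$, where $X$ is a tuple of bits, let $\Delta(X\mid Y)$ be the least total variation distance from the law of $(X,Y)$ to a law under which $X$ is uniform and independent of $Y$.

This quantity does not increase if we drop bits of $X$, or replace $Y$ by a function of $Y$ and independent randomness. It is subadditive for independent pairs $(X,Y)$ and $(X',Y')$.

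**Lemma 4.1.** Let $X=(X_1,\dots,X_k)$ and let $\Lambda$ take at most $t$ values. If the law of $(X_j,Y,\Lambda)$ is the same for all $j$, then
$$\Delta(X_1\mid Y,\Lambda)\le\Delta(X\mid Y)+\sqrt{t/k}.$$

*Proof.* Take $(X',Y')$ at distance $\Delta(X\mid Y)$ from $(X,Y)$, with $X'$ uniform and independent of $Y'$. Generate $\Lambda'$ from $(X',Y')$ using the conditional law of $\Lambda$ given $(X,Y)$, extended arbitrarily where it is undefined. The two triples are still at distance $\Delta(X\mid Y)$.

Write $\mathrm I$ for mutual information. Since the $X'_j$ and $Y'$ are independent,
$$\sum_j\mathrm I(X_j';Y',\Lambda')\le\mathrm I(X';Y',\Lambda')=\mathrm I(X';\Lambda'\mid Y')\le\log t.$$
Some summand is at most $(\log t)/k$. For that $j$, Pinsker's inequality gives $\Delta(X'_j\mid Y',\Lambda')\le\sqrt{t/k}$. The triangle inequality and the symmetry assumption finish the proof. ∎

A *cell* is a pair $(i,n)\in I_0\times\omega$. It lies in *row* $n$ and takes values in the alphabet for $g_i(n)$. A *$D$-cell* is a cell whose coordinate is in $D$. A *law* on a finite set of cells is a finitely supported probability distribution on their assignments, with rational probabilities.

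Let $u\subseteq u'\subseteq I_0$ be finite and let $N\le N'$. A *block* over $(u,N)$ is a law $\beta$ on $(u'\times N')\setminus(u\times N)$.

A *witness* for $\beta$ is a finite rational probability space carrying these cells with law $\beta$. For each $r\in u\cap I_{\mathsf R}$ it also carries random strings
$$r^1,\dots,r^{K_N}\in2^{[N,N')},$$
called the *copies* of $r$, where $r^1$ is the actual string of cells of $r$. The *variables* of the witness are these copies and the cells at all other coordinates. For a source $z\in u$, let $Y_z$ be the tuple of all variables whose coordinate does not see $z$. We require:

* **(L1)** Permuting the copies of any $r\in u\cap I_{\mathsf R}$ preserves the joint law of the variables.
* **(L2)** For $r\in u\cap I_{\mathsf R}$, we have $\Delta(r^1,\dots,r^{K_N}\mid Y_r)\le2^{-N}-2^{-N'}$.
* **(L3)** For $e\in u\cap I_{\mathsf E}$ and $N\le m<N'$, every function of $Y_e$ equals the cell $(e,m)$ with probability at most $2^{-m}/K_N$.

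A block is *legal* if it has a witness.

A *head* is a triple $p=(u,N,\nu)$, where $u\subseteq I_0$ is finite and $\nu$ is any law on $u\times N$. Its *shape* is $(u,N)$ and its *height* is $N$. Order the set $\mathbb P$ of heads by
$$(u',N',\nu')\le(u,N,\nu)\iff u\subseteq u',\ N\le N',\ \text{and }\nu'=\nu\times\beta\text{ for a legal block }\beta.$$

This relation is transitive. Take independent witnesses for two successive blocks. For $r\in u\cap I_{\mathsf R}$, concatenate the $j$-th copies for $j\le K_N$, and discard all other auxiliary copies. Then (L1) is preserved and (L2) follows by subadditivity. Condition (L3) holds because independent information does not help in guessing a cell, and $K_{N'}\ge K_N$.

We can always extend a head by adding coordinates with constant cells. We can also add a *default row* $n$. Its cells are independent: fair bits at type $\mathsf R$, uniform on $\{0,\dots,M_n-1\}$ at type $\mathsf E$, and arbitrary constants elsewhere. Independent fair copies witness legality. Write $p^n$ for the extension of $p$ by default rows $N,\dots,n$, with all constants $0$.

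The next lemma lets one cell contain a value computed from arbitrarily many later rows.

**Lemma 4.2 (Insertion).** Let $p=(u,N,\nu)$, let $y\in u$, and let $D\subseteq I\setminus\{y\}$ be countable. Assume one of the following.

(a) $y$ has type $\mathsf W$ and $D\cap I_{\mathsf R}\subseteq Z(y)$. Put $u_0=\varnothing$.

(b) $y$ has type $\mathsf C$, and $u_0=(u\cap Z(D))\setminus Z(y)$ is disjoint from $D$.

For all large $n$ the following holds. Let $q\le p^n$, and let $\varphi$ be a function of the $D$-cells of $q$, with values in $2^{l_n}$ in case (a) and in $\omega$ in case (b). Then there is $q^+\le p$, of the same shape as $q$, such that:

* $q^+$ and $q$ have the same marginal on the cells other than $(y,n)$ and the $u_0$-cells;
* under $q^+$, the value of $\varphi$ belongs to the value of $(y,n)$ with probability one.

*Proof.* Take $n\ge\max(N,|u|)$ so large that the support $\Sigma$ of the law of $p^n$ has at most $(M_0\cdots M_n)^n$ elements. Let $N'$ be the height of $q$. Fix a witness for its block over $p^n$. It has $K_{n+1}$ copies of each $r\in u\cap I_{\mathsf R}$.

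Replace all variables of sources in $u_0$ by fresh independent ones, distributed as in default rows. Conditions (L1)–(L3) still hold: for every other source $z$, we have only replaced components of $Y_z$ by independent noise.

Let $\Lambda$ be the set of all values of $\varphi$ obtained as follows:

* give the cells in $u\times(n+1)$ any assignment from $\Sigma$;
* read the later cells of each $r\in u\cap I_{\mathsf R}$ from any one of its first $K_n$ copies;
* give the remaining cells their actual values.

Then $|\Lambda|\le|\Sigma|K_n^{|u|}\le L_n$.

Keep only the first $K_n$ copies of each $r$. Prepend an independent default row $n$, with independent fair copies, and put $\Lambda$ in the cell $(y,n)$. This is a block over $(u,n)$. Let $q^+$ be its product with the marginal of $p^n$ on $u\times n$. Both listed conclusions hold, so it remains to check legality.

Condition (L1) holds because $\Lambda$ is symmetric in the retained copies. The source variables in row $n$ are independent of everything else, so they satisfy their requirements. Consider the later rows of a source $z\in u$.

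If $z\in u_0$, its variables are independent of all others, including $\Lambda$, because $z\notin D$. If $y$ sees $z$, then $\Lambda$ is not part of the new $Y_z$. If no member of $D$ sees $z$, then $\Lambda$ is a function of the old $Y_z$. In the last two situations the old estimates suffice. These three situations cover case (b).

In case (a), $\Lambda$ takes at most $t_n$ values. If $z$ has type $\mathsf E$, revealing $\Lambda$ multiplies the best guessing probability by at most $t_n$. Since $K_{n+1}\ge t_nK_n$, condition (L3) follows.

Finally, suppose $z=r$ has type $\mathsf R$ and $y$ does not see it. Then $r\notin D$, so $\Lambda$ is a function of variables other than the copies of $r$. Split the old copies into $4^{n+1}t_n$ groups of size $K_n$. By (L1), Lemma 4.1 applies and gives
$$\Delta(r^1,\dots,r^{K_n}\mid Y_r,\Lambda)\le(2^{-n-1}-2^{-N'})+2^{-n-1}=2^{-n}-2^{-N'}.$$
This is (L2) for the new block. ∎

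## 5. The auxiliary forcing

As usual, we speak of generic objects as if $V$ were a countable transitive model.

Let $\Omega$ be the space of all sequences $(g_i)_{i\in I}$ of reals of the appropriate types. An *event* or a *function on $\Omega$* will always be Borel, coded in $V$, and given with a countable *support* $D\subseteq I$ on which it depends. If $\sigma$ assigns finitely many values $g_i(n)$, then $f[\sigma]$ is the function that overwrites these values by $\sigma$ and then applies $f$. It has the same support as $f$.

A generic $G\subseteq\mathbb P$ determines a probability measure $\mu$ on the coordinates in $I_0$. For each $(u,N,\nu)\in G$, this measure is the product of $\nu$ and a *tail* measure on the remaining cells.

Well-order $I_{\mathsf H}$ so that $h'\in P(h)$ implies $h'<h$. Over $V[G]$, perform a finite support iteration adding reals $d_h$, as follows.

At stage $h$, consider each function $f:\Omega\to\omega^\omega$ with support in $\mathcal A(h)$. Substitute the earlier reals $d_{h'}$ for its $\mathsf H$-coordinates, and put
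$$\hat f(n)=\min\{k:\mu(f(n)>k)\le2^{-n}\}.$$
Let $\mathcal H_h$ consist of the functions in the current model that are pointwise below a maximum of finitely many such $\hat f$. The iterand is Hechler forcing restricted to $\mathcal H_h$. Its elements are pairs $(s,F)\in\omega^{<\omega}\times\mathcal H_h$. We have $(s',F')\le(s,F)$ if $s'\supseteq s$, $F'\ge F$, and $s'(n)\ge F(n)$ for $|s|\le n<|s'|$.

A generic object $(G,(d_h)_h)$ for the whole forcing is called a *run*. It determines a measure $\mathbf P$ on $\Omega$: use $\mu$ on $I_0$, and let $g_h=d_h$ almost surely.

A *condition* will mean a tuple
$$a=(p,(s_h,F_h)_{h\in v}),$$
where $p$ is a head, $v\subseteq I_{\mathsf H}$ is finite, $s_h\in\omega^{<\omega}$ is a *stem*, and $F_h$ is a finite set of functions into $\omega^\omega$ with supports in $\mathcal A(h)$. Members of $F_h$ are called *promises*. A run *satisfies* $a$ if $p\in G$, each $s_h\subseteq d_h$, and each promise $f\in F_h$ is kept:
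$$\mathbf P(f(n)>d_h(n))\le2^{-n}\qquad\text{for all }n\ge|s_h|.$$

These tuples represent a dense subset of the auxiliary forcing, by the usual induction on the largest coordinate of a finitely supported condition. Hence every condition is satisfied by some run, and any statement true of a run is forced by a condition that the run satisfies.

**Lemma 5.1 (Modification).** Each of the following operations turns a run into a run.

(a) Replace a head in $G$ by any head of the same shape, keeping the tail and all $d_h$.

(b) Change finitely many values of one $d_h$.

*Proof.* For (a), the map $\nu\times\beta\mapsto\nu'\times\beta$ is an isomorphism between the cones below the two heads. It gives a generic $G'$ with $V[G']=V[G]$.

For any $f$, the function $f^*=\max_{\sigma\in\operatorname{supp}\nu'}f[\sigma]$ bounds $f$ almost surely under the new measure. It does not depend on the head cells, so it has the same law under both measures. The same argument works with the measures exchanged. By induction on $h$, the sets $\mathcal H_h$, and hence the iteration, are unchanged.

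For (b), the cones below $(s,0)$ and $(s',0)$ are isomorphic when $|s|=|s'|$. So the changed real is generic for the same iterand and generates the same extension. Every later $\mathcal H_{h'}$ is unchanged, because the functions defining it are closed under $f\mapsto f[\sigma]$. ∎

**Lemma 5.2 (Repair).** Let $D$ be countable. Suppose a run contains the head of $a$ and satisfies its requirements at all $h\in v\cap\overline D$. Then finite changes to the $d_h$ with $h\in v\setminus\overline D$ produce a run satisfying $a$.

*Proof.* Treat these $h$ in increasing order. In every run, genericity gives $\hat f\le^*d_h$ for $f\in F_h$. Install the stem $s_h$ and raise finitely many later values to keep these promises. This affects no promise at an earlier coordinate or at a coordinate in $\overline D$. ∎

**Lemma 5.3 (Common tail).** Suppose $a_1,\dots,a_k$ have heads $p_1,\dots,p_k$ of the same height $N$, and their stems are equal at shared coordinates. Let $u^*\subseteq I_0$ be a finite set containing the coordinates of these heads. Let $\Sigma$ be a finite set of assignments on $u^*\times N$.

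There is a run with a head of shape $(u^*,N)$ such that, for every $j$, replacing this head by any $q\le p_j$ of the same shape and supported in $\Sigma$ gives a run satisfying $a_j$.

*Proof.* Take any head of shape $(u^*,N)$ and all the given stems. At each $h$, make the promises $f[\sigma]$, where $\sigma\in\Sigma$ and $f$ is a promise of some $a_j$ at $h$. Choose a run satisfying this condition.

After a head replacement, $\mathbf P(f(n)>d_h(n))$ is a convex combination of the probabilities for the functions $f[\sigma]$. Those probabilities have not changed, so the promises of $a_j$ are kept. ∎

## 6. Proof of Theorem 3.1

Call an event *negligible* if it is forced to have $\mathbf P$-measure zero. The negligible events form a proper $\sigma$-ideal, defined in $V$. Let $\mathbb B$ be the algebra of events supported in $I'$, modulo this ideal.

**Lemma 6.1.** The algebra $\mathbb B$ has property (a) of Theorem 3.1.

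*Proof.* Given non-negligible events $A_\xi$, choose conditions $a_\xi$ forcing positive rational lower bounds for $\mathbf P(A_\xi)$. Pass to an uncountable set on which the following hold.

* Each $a_\xi$ forces $\mathbf P(A_\xi)>\delta$, for one $\delta>0$.
* The sets $v_\xi$ form a $\Delta$-system, and the stems agree on its root.
* The heads have one height $N$, and their coordinate sets $u_\xi$ form a $\Delta$-system.
* Type-preserving bijections fixing the root identify all the head laws with one law $\nu$.

Let $m=|\operatorname{supp}\nu|$. Take any $k$ of the remaining indices and call them $1,\dots,k$.

For $\sigma\in\operatorname{supp}\nu$ and $\bar\sigma\in(\operatorname{supp}\nu)^k$, define an assignment $[\sigma;\bar\sigma]$ on $(\bigcup_j u_j)\times N$. On the root use $\sigma$, and on the rest of $u_j$ use $\sigma_j$. Apply Lemma 5.3 to all these assignments. Let $\mathbf P_{\sigma,\bar\sigma}$ be the measure of the resulting run with the deterministic head $[\sigma;\bar\sigma]$.

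Fix $j$ and all $\sigma_i$ with $i\ne j$. If $\sigma_j$ has law $\nu$, then the law of $[\sigma_j;\bar\sigma]$ extends the head of $a_j$ by constants. Therefore
$$\sum_{\sigma_j}\nu(\sigma_j)\,\mathbf P_{\sigma_j,\bar\sigma}(A_j)>\delta.$$
Average over the other $\sigma_i$ and sum over $j$. We obtain one $\bar\sigma$ with $\sum_j\mathbf P_{\sigma_j,\bar\sigma}(A_j)>\delta k$. Grouping the indices by the value of $\sigma_j$, we find $\sigma$ such that
$$\sum_{j:\,\sigma_j=\sigma}\mathbf P_{\sigma,\bar\sigma}(A_j)>\delta k/m.$$

This sum uses a single measure. So more than $\delta k/m$ of the events have an intersection of positive measure in one run, and that intersection is not negligible. Take $\varepsilon=\delta/m$. ∎

**Lemma 6.2.** Let $f$ be a function with support $D$ whose values are challenges of type $T$. If $i\in I_T$ is free over $D$, then in every run $g_i$ beats $f$ almost surely.

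*Proof.* In a run the $\mathsf H$-coordinates are constant. So every countably valued function with support $D$ can be approximated in probability by functions of finitely many $D$-cells. These approximations can be taken in $V$.

*Type $\mathsf H$.* We have $\hat f\le^*d_i$, so the Borel–Cantelli lemma applies.

*Type $\mathsf E$.* Choose a head in $G$ containing $i$, of height $N$. No member of $D$ sees $i$, and the head is independent of every block extending it. By (L3) and approximation, $\mathbf P(g_i(m)=f(m))\le2^{-m}$ for $m\ge N$. Apply Borel–Cantelli.

*Type $\mathsf R$.* Enlarge the null set given by $f$ to its closure under finite changes. Choose a head in $G$ containing $i$, of height $N$. By (L2), the joint law of $g_i{\restriction}[N,\omega)$ and $(g_j)_{j\in D}$ is within $2^{1-N}$ of the product of the fair coin measure and its second marginal. Indeed, this holds for all finite marginals and therefore for the full laws.

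By Fubini's theorem, $g_i$ belongs to the null set with probability at most $2^{1-N}$. The height $N$ can be arbitrarily large.

For the remaining types, beating means succeeding in infinitely many rows. It suffices to prove the following:

> $(*)$ For every condition $a$, every $n_0$ and every $\varepsilon>0$, there are $n\ge n_0$ and a run satisfying $a$ in which success in row $n$ has probability greater than $1-\varepsilon$.

Then no condition can force the probability of a success beyond $n_0$ to be at most $1-\varepsilon$. We may assume that the head $p$ of $a$ contains $i$. Take $n$ large.

*Type $\mathsf U$.* Take a run satisfying $a$ and containing $p^n$. Choose $k$ with $\mathbf P(f(n)<k)>1-\varepsilon$. Change the constant in cell $(i,n)$ to $k$. The new head still extends $p$, and the law on $\overline D$ is unchanged. Lemma 5.2 gives $(*)$.

*Type $\mathsf C$.* Take a run satisfying $a$ and containing $p^n$. Choose $q\le p^n$ in $G$ and a function $\varphi$ of its $D$-cells with $\mathbf P(f(n)=\varphi)>1-\varepsilon$. Since $i$ is free over $D$, the set $u_0$ in Lemma 4.2(b) is disjoint from $\overline D$. Replace $q$ by $q^+$. The law on $\overline D$ is unchanged, and now $\mathbf P(f(n)\in g_i(n))>1-\varepsilon$. Apply Lemma 5.2.

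*Type $\mathsf W$.* The cell $(i,n)$ has a finite alphabet. Strengthen each promise $f'$ of $a$ to $\max_\sigma f'[\sigma]$, where $\sigma$ ranges over all assignments to this cell. The new promises do not depend on the cell.

Take a run satisfying the strengthened condition and containing $p^n$. Choose $q\le p^n$ in $G$ and a function $\varphi$ of its $D$-cells with $\mathbf P(f{\restriction}l_n=\varphi)>1-\varepsilon$. Replace $q$ by the head $q^+$ from Lemma 4.2(a). The law away from $(i,n)$ is unchanged, so all promises are kept. Since $i\notin D$, we also have $\mathbf P(f{\restriction}l_n\in g_i(n))>1-\varepsilon$. ∎

The algebra $\mathbb B$ is $\sigma$-complete and ccc, hence complete. Counting Borel codes gives the bound on its size.

Its generic filter determines a point $\bar g=(g_i)_{i\in I'}$. By induction on Borel codes, an event belongs to the filter exactly when it contains $\bar g$. Using countable maximal antichains, every name for a real is forced to equal $f(\bar g)$ for a function $f$ with countable support in $I'$. Lemma 6.2 now gives property (b). This proves Theorem 3.1. ∎

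## 7. Proofs of Theorems B and D

**Lemma 7.1.** Let $\chi=\chi^{\aleph_0}$ be infinite. Add $\chi$ Cohen reals, and then force with an algebra of size at most $\chi$ having property (a) of Theorem 3.1. The extension satisfies $\operatorname{add}(\mathcal N)=\aleph_1$ and $\operatorname{cof}(\mathcal N)=\mathfrak c=\chi$.

*Proof.* A slalom is a sequence $S$ with $|S(n)|\le n+1$. It *captures* $x$ if $x(n)\in S(n)$ for almost all $n$. By Bartoszyński's theorem [BJ, Section 2.3], $\operatorname{add}(\mathcal N)$ is the least size of a family not captured by one slalom, and $\operatorname{cof}(\mathcal N)$ is the least number of slaloms needed to capture all reals.

Work in the Cohen extension, and let $L\subseteq\omega^\omega$ be the set of added Cohen reals. Every $\le^*$-bounded subset of $L$ is countable.

Suppose a name $\dot S$ captures each of uncountably many $x\in L$ with nonzero Boolean value. For some $m$, uncountably many of the values $[\![\forall n\ge m\ x(n)\in\dot S(n)]\!]$ are nonzero. Property (a) gives an uncountable $L'\subseteq L$ and $\varepsilon>0$ with
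$$|\{x(n):x\in L'\}|\le(n+1)/\varepsilon\qquad(n\ge m).$$
Then $L'$ is bounded, a contradiction.

So each slalom in the final model captures only countably many members of $L$. Hence $\operatorname{add}(\mathcal N)=\aleph_1$ and $\operatorname{cof}(\mathcal N)\ge\chi$. Counting names gives $\mathfrak c\le\chi$. ∎

### Proof of Theorem B

First add $\chi$ Cohen reals. Let $\Theta$ be the set of the six proposed values. All intervals below are taken in $\Theta$.

For $S\subseteq\Theta$, a *family with directions $S$* is a copy of $\prod_{\theta\in S}\theta$, ordered coordinatewise. Let $\beta_T,\delta_T$ be the proposed values of $\mathfrak b_T,\mathfrak d_T$.

* If $\beta_T\le\delta_T$, let $I_T$ be one family, with directions $[\beta_T,\delta_T]$.
* Otherwise let $I_T$ consist of two families, with directions $\{\beta_T\}$ and $\{\delta_T\}$.

All families are disjoint. Write $S_i$ for the directions of the family containing $i$. Put $j\prec i$ if $j(\theta)<i(\theta)$ for every $\theta\in S_i\cap S_j$. For $h,w,c$ of types $\mathsf H,\mathsf W,\mathsf C$, define
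$$P(h)=\{j:j\prec h\},\qquad Z(w)=\{r\in I_{\mathsf R}:r\prec w\},$$
$$Z(c)=\{z\text{ a source}:z(\theta)<c(\theta)\text{ for some }\theta\in S_z\cap S_c\}.$$
There is only one family of type $\mathsf H$, so this is a pattern.

**Claim.** For every countable $D$, all sufficiently large members of each family are free over $D$.

A family with directions $S$ is ${<}\min S$-directed and has size $\max S$. So the claim and Theorem 3.1 give $\mathfrak b_T\ge\beta_T$ and $\mathfrak d_T\le\delta_T$ for every $T$. Each middle cardinal occurs once as a $\mathfrak b_T$ and once as a $\mathfrak d_T$. With Lemma 7.1, this proves the theorem.

*Proof of the claim.* First we check that $S_i\cap S_j\ne\varnothing$ for the type pairs
$$(\mathsf R,\mathsf W),\quad(\mathsf E,\mathsf C),\quad(\mathsf U,\mathsf H),\quad(\mathsf C,\mathsf H),\quad(\mathsf C,\mathsf R).$$
For the first three, we are comparing an interval with one of its endpoints. For the last two, use (0).

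* If $n_{\mathcal M}<c_{\mathcal M}$, both values lie in $[b,d]$ and in $[c_{\mathcal N},n_{\mathcal N}]$.
* Otherwise $[c_{\mathcal M},n_{\mathcal M}]$ meets $[b,d]$ at $\max(b,c_{\mathcal M})$. If $c_{\mathcal N}\le n_{\mathcal N}$, it meets $[c_{\mathcal N},n_{\mathcal N}]$ at $\max(c_{\mathcal N},c_{\mathcal M})$. If $n_{\mathcal N}<c_{\mathcal N}$, it contains both these values.

Since the families are countably directed, this proves the claim for every type except $\mathsf C$. It also shows that every sufficiently large $c$ lies outside $\overline D$ and sees all sources in $D$.

Fix $y\in D$ of type $\mathsf W$ or $\mathsf C$, fix $h\in D\cap I_{\mathsf H}$, and fix a family of sources with directions $S$. It remains to show that every sufficiently large $c$ sees all members of $Z(y)\cap P(h)$ in this family.

If there is $\theta\in S_c\cap S\cap S_h$, it suffices to have $c(\theta)\ge h(\theta)$. This always applies when $n_{\mathcal M}<c_{\mathcal M}$, since then $S_c\subseteq S_h$.

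So assume $c_{\mathcal M}\le n_{\mathcal M}$ and $S_c\cap S\cap S_h=\varnothing$. There is then only one family of type $\mathsf C$. If $y$ has type $\mathsf C$, every $c\ge y$ satisfies $Z(c)\supseteq Z(y)$.

Suppose $y$ has type $\mathsf W$, so that only sources of type $\mathsf R$ matter. It suffices to show $S_y\subseteq S_c$, because we can then take $c(\theta)\ge y(\theta)$ for some $\theta\in S_y\cap S$.

If $n_{\mathcal N}\le c_{\mathcal N}$, the inclusion follows from (0). Otherwise the three intervals $S_c$, $[c_{\mathcal N},n_{\mathcal N}]$ and $[b,d]$ have no common point, although the first meets both others. So the last two are disjoint. There are two possibilities.

* If $n_{\mathcal N}<b$, then (I) gives $c_{\mathcal M}\le c_{\mathcal N}<n_{\mathcal N}<b\le n_{\mathcal M}$.
* If $d<c_{\mathcal N}$, then (II) gives $c_{\mathcal M}\le d<c_{\mathcal N}<n_{\mathcal N}\le n_{\mathcal M}$.

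In both cases $S_y\subseteq S_c$. ∎

### Proof of Theorem D

We apply Theorem 3.1 with $I'=I$. Types not mentioned are empty, and coordinate sets of different types are made disjoint.

**(1)** Let $I_{\mathsf C}=\lambda$, $I_{\mathsf E}=[\lambda]^{\aleph_0}$ and $I_{\mathsf H}=[\lambda]^{<\kappa}\times\kappa$. Let $c$ see $e$ exactly when $c\notin e$. Let $P(s,\xi)$ consist of all $c\in s$, all $e\subseteq s$, and all $(s',\xi')$ with $s'\subseteq s$ and $\xi'<\xi$.

Given a countable $D$, choose $s\in[\lambda]^{<\kappa}$ including $D\cap I_{\mathsf C}$, every $e\in D$, and the first component of every $h\in D$. Each $c\notin s$ lies outside $\overline D$ and sees every source in $\overline D$. So all but fewer than $\kappa$ coordinates of type $\mathsf C$ are free over $D$. This gives $\operatorname{non}(\mathcal M)\le\kappa$ and $\operatorname{cov}(\mathcal M)\ge\lambda$.

Every $e\notin D$ that includes $D\cap I_{\mathsf C}$ is free over $D$. Hence $\operatorname{cov}(\mathcal M)\le\lambda^{\aleph_0}=\lambda$. Finally, any fewer than $\kappa$ countable sets are contained in one $P(h)$, so $\mathfrak b\ge\kappa$. Thus $\operatorname{add}(\mathcal M)=\operatorname{non}(\mathcal M)=\kappa$.

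**(2)** Let $I_{\mathsf E}=\kappa\times\lambda$ and $I_{\mathsf C}=[\kappa]^{\aleph_0}\sqcup\lambda$. Put $Z(s)=s\times\lambda$ and $Z(\xi)=\kappa\times\xi$.

Some $s$ is free over any given countable set, so $\operatorname{non}(\mathcal M)\le\kappa$. A large $\xi$ is free over any fewer than $\lambda$ countable sets, so $\operatorname{cov}(\mathcal M)\ge\lambda$.

Given fewer than $\kappa$ countable sets, choose $\alpha<\kappa$ outside every $s$ occurring in them, and choose $\xi<\lambda$ large. Then $(\alpha,\xi)$ is free over all of them. Hence $\operatorname{non}(\mathcal M)\ge\kappa$ and $\operatorname{cov}(\mathcal M)\le|I_{\mathsf E}|=\lambda$.

**(3)** Let $I_{\mathsf E}=\lambda$, $I_{\mathsf C}=[\lambda]^{<\kappa}$ and $Z(c)=c$. Over each countable set, all but fewer than $\kappa$ sources are free. So $\operatorname{cov}(\mathcal M)\le\kappa$ and $\operatorname{non}(\mathcal M)\ge\lambda$. All sufficiently large $c$ are also free, which gives the reverse inequalities. ∎

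## 8. The last two orders, and Theorem C

A strict order violates (I) exactly when it begins
$$\operatorname{cov}(\mathcal N)<\operatorname{cov}(\mathcal M)<\operatorname{non}(\mathcal N)<\mathfrak b,$$
followed by $\mathfrak d$ and $\operatorname{non}(\mathcal M)$ in either order. It violates (II) exactly when $\mathfrak b$ and $\operatorname{cov}(\mathcal M)$, in either order, are followed by
$$\mathfrak d<\operatorname{cov}(\mathcal N)<\operatorname{non}(\mathcal M)<\operatorname{non}(\mathcal N).$$

Over a model of GCH, Theorem B realizes the other 57 orders with values $\aleph_2,\dots,\aleph_7$ and $\chi=\aleph_8$. Theorem A refutes the first two, and refutes the second two when $\mathfrak c<\aleph_\omega$. So the next proposition completes Theorem C.

**Proposition 8.1.** Assume GCH. Let $\{\beta,\kappa\}=\{\aleph_2,\aleph_3\}$, $\delta=\aleph_4$, $\rho=\aleph_5$ and $\lambda=\aleph_{\omega_4}$. A ccc forcing gives
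$$\mathfrak b=\beta,\quad\operatorname{cov}(\mathcal M)=\kappa,\quad\mathfrak d=\delta,\quad\operatorname{cov}(\mathcal N)=\rho,\quad\operatorname{non}(\mathcal M)=\lambda,\quad\operatorname{non}(\mathcal N)=\lambda^+,$$
together with $\operatorname{add}(\mathcal N)=\aleph_1$ and $\operatorname{cof}(\mathcal N)=\mathfrak c=\lambda^{++}$.

### The pattern

In the GCH model, put $\mathcal C=[\lambda]^{<\kappa}$ and $\mathcal R=[\lambda]^{<\rho}$. Their sizes are $\lambda$ and $\lambda^+$. Choose increasing unions
$$\mathcal R=\bigcup_{\alpha<\lambda^+}\mathcal R_\alpha,\qquad\mathcal R_\alpha=\bigcup_{\eta<\delta}\mathcal R_{\alpha,\eta},\qquad|\mathcal R_{\alpha,\eta}|<\lambda.$$
Now add $\lambda^{++}$ Cohen reals. By the ccc, $\mathcal C$ and $\mathcal R$ remain cofinal in $[\lambda]^{<\kappa}$ and $[\lambda]^{<\rho}$.

Use the following coordinates.

* Type $\mathsf H$: a family with directions $\{\beta,\delta\}$, as in Section 7.
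* Type $\mathsf U$: two families, with directions $\{\beta\}$ and $\{\delta\}$.
* Type $\mathsf E$: all $e<\lambda$.
* Type $\mathsf C$: all $c\in\mathcal C$.
* Type $\mathsf R$: all $(r,X)$ with $r\in\mathcal R$ and $X:\lambda^+\to\omega_1$.
* Type $\mathsf W$: all $\zeta<\rho$, and all $(\alpha,Y)$ with $\alpha<\lambda^+$ and $Y:\mathcal R\to\omega_1$.

Seeing is defined as follows.

* $c$ sees $e$ iff $e\in c$, and sees $(r,X)$ iff $c\not\subseteq r$.
* $\zeta$ sees $(r,X)$ iff $\zeta\notin r$.
* $(\alpha,Y)$ sees $(r,X)$ iff $r\in\mathcal R_\alpha$ and $X(\alpha)=Y(r)$.

Let $P(h)$ consist of all coordinates of types $\mathsf R,\mathsf E,\mathsf W$, the coordinates $j\prec h$ of types $\mathsf H,\mathsf U$, and the $c\in\mathcal C$ with $c\cap\delta\subseteq h(\delta)$. A countable $D\subseteq P(h)$ belongs to $\mathcal A(h)$ iff
$$\text{whenever }(\alpha,Y)\in D\text{ sees }(r,X)\in D,\text{ we have }r\in\mathcal R_{\alpha,h(\delta)}.$$

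Let $I'$ consist of the coordinates in which $X$ or $Y$, if present, is constantly $0$. Then $|I'|=\lambda^+$. The other coordinates are there only to provide automorphisms.

For this pattern we need a stronger form of the $\mathsf C$ case of Lemma 6.2.

**Lemma 8.2.** For every countable $D\subseteq I'$, all sufficiently large $c\in\mathcal C$ have the following property. If $f:\Omega\to\omega^\omega$ has support $D$, then in every run $g_c$ beats $f$ almost surely.

*Proof.* Choose $\eta<\delta$ above $h(\delta)$ for all $h\in D\cap I_{\mathsf H}$. Take $c$ large enough that:

* it contains $\eta$, every $e\in D$ and every $\zeta\in D$;
* it properly includes every $c'\in D\cap I_{\mathsf C}$;
* it contains a point outside $r$ for each $(r,0)\in D$;
* it contains a point outside $\bigcup\mathcal R_{\alpha,\eta}$ for each $(\alpha,0)\in D$.

The last requirement can be met because these unions have size less than $\lambda$.

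Then $c\notin\overline D$. Moreover, if a member of $D$ sees a source that $c$ does not see, then that member is some $(\alpha,0)$, and the source is some $(r,X)$ with $c\subseteq r$. In that case $r\notin\mathcal R_{\alpha,\eta}$.

We prove $(*)$ from Lemma 6.2. Fix $n_0$, $\varepsilon$, and a condition $a$ whose head $p$ contains $c$. Let $D^*$ be a countable set containing $D$, the coordinates of $a$, and the supports of its promises.

*Step 1: moving the unseen sources.* Let $Q$ be the countable set of pairs $(\alpha,r)$ such that $(\alpha,0)\in D$, $r\in\mathcal R_\alpha$, $c\subseteq r$, and some $(r,X)$ belongs to $D^*$. Choose a nonzero $\xi<\omega_1$ different from all $X(\alpha)$ and $Y(r)$ with $(\alpha,r)\in Q$ and $(r,X),(\alpha,Y)\in D^*$.

For $Q'\subseteq Q$, define an involution $\pi_{Q'}$ of $I$. For each $(\alpha,r)\in Q'$, it applies the transposition $(0\ \xi)$ to $X(\alpha)$ in every coordinate $(r,X)$, and to $Y(r)$ in every coordinate $(\alpha,Y)$. It fixes everything else.

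This map preserves types, seeing, and every $P(h)$ and $\mathcal A(h)$. So it induces an automorphism of $\mathbb P$ that leaves every $\mathcal H_h$ unchanged. It therefore sends conditions to conditions and runs to runs.

Let $\tau$ act as $\pi_Q$ on type $\mathsf R$ and as the identity elsewhere. It is an involution fixing $D\cup\{c\}$ pointwise, and it has three further properties.

1. For $y,z\in D^*$, if $\tau y$ sees $\tau z$, then $y$ sees $z$.
2. Every source in $\tau D^*$ seen by a member of $D$ is seen by $c$.
3. If $h\in\overline D\cap I_{\mathsf H}$ and $D'\in\mathcal A(h)$ is contained in $D^*$, then $\tau$ agrees on $D'$ with some $\pi_{Q'}$.

Property 1 follows from the choice of $\xi$. For property 2, a counterexample would be some $(r,X)\in\tau D^*$ with $X(\alpha)=0$ for a pair $(\alpha,r)\in Q$. No such coordinate exists.

For property 3, let $Q'$ consist of those $(\alpha,r)\in Q$ for which some $(r,X)\in D'$ has $X(\alpha)=0$. The two maps agree on $D'\cap I_{\mathsf R}$. Suppose $(\alpha,Y)\in D'$ and $(\alpha,r)\in Q'$. If $Y(r)=0$, the definition of $\mathcal A(h)$ gives $r\in\mathcal R_{\alpha,\eta}$, contrary to $c\subseteq r$. Also $Y(r)\ne\xi$. Thus $\pi_{Q'}$ fixes $(\alpha,Y)$.

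*Step 2: insertion.* List the promises of $a$ at coordinates in $\overline D$ as $f_1,\dots,f_k$, with supports $D_1,\dots,D_k$. By property 3, choose automorphisms $\pi_j$ agreeing with $\tau$ on $D_j$. Let $a^\tau$ have the renamed head $\tau p$, the stems of $a$ at coordinates in $\overline D$, and the corresponding promises $\pi_jf_j$.

Take $n\ge n_0$ large, and take a run satisfying $a^\tau$ and containing $(\tau p)^n$. Approximate $f(n)$ by a function $\varphi$ of finitely many $D$-cells. Choose a condition $a'$ forcing both that $a^\tau$ is satisfied and that
$$\mathbf P(f(n)=\varphi)>1-\varepsilon.$$
We may assume its head $q=(u',N',\nu')$ extends $(\tau p)^n$ and contains the cells of $\varphi$. By property 2, Lemma 4.2(b) applies with $u_0=\varnothing$. It gives $q^+\le\tau p$.

*Step 3: moving back.* Put $u^*=u'\cup\tau u'\cup\bigcup_j\pi_ju'$. Define a head $q^*$ of shape $(u^*,N')$ as follows. Sample $q^+$, give each $i\in D^*\cap\tau u'$ the sampled cells of $\tau i$, and set all other cells to $0$.

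Then $q^*\le p$. To see this, rename a witness for $q^+\le\tau p$ and discard the unused variables. By property 1, each new tuple $Y_z$ consists of constants and components of the old $Y_{\tau z}$.

Apply Lemma 5.3 to $a',\pi_1a',\dots,\pi_ka'$, with their heads padded by zeros to shape $(u^*,N')$. Put the head $q^*$ in front of the resulting common tail.

On $D$, this run has the same law as the run with padded head $q$. So $\mathbf P(f(n)=\varphi)>1-\varepsilon$. On $D_j$, it has the same law as the run with padded head $\pi_jq$, because $\tau$ and $\pi_j$ agree there and $c\notin D_j$. Since $\pi_ja'$ forces that the promise $f_j$ is kept, our run keeps it too.

Finally, $\varphi\in g_c(n)$ almost surely under $q^*$. Lemma 5.2 now gives $(*)$. ∎

### Proof of Proposition 8.1

Force with the algebra $\mathbb B$ of Section 6 for this pattern and this $I'$. Lemma 8.2 gives $\operatorname{cov}(\mathcal M)\ge\kappa$ and $\operatorname{non}(\mathcal M)\le|\mathcal C|=\lambda$. For the other bounds, let $D\subseteq I'$ be countable and apply Theorem 3.1.

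* All but fewer than $\kappa$ coordinates of type $\mathsf E$ are free over $D$. Hence $\operatorname{cov}(\mathcal M)\le\kappa$ and $\operatorname{non}(\mathcal M)\ge\lambda$.
* All sufficiently large members of the $\mathsf H$ and $\mathsf U$ families are free over $D$. Hence $\mathfrak b=\beta$ and $\mathfrak d=\delta$.
* Every sufficiently large $\zeta<\rho$ is free over $D$, and so is $(\alpha,0)$ for every sufficiently large $\alpha<\lambda^+$. Hence $\operatorname{cov}(\mathcal N)\le\rho$ and $\operatorname{non}(\mathcal N)\ge\lambda^+$.
* A coordinate $(r,0)\notin D$ is free over $D$ if $r$ includes each $c\in D$, contains each $\zeta\in D$, and lies outside $\mathcal R_\alpha$ for each $(\alpha,0)\in D$. Every member of $\mathcal R$ has $\lambda^+$ supersets in $\mathcal R$, while $|\mathcal R_\alpha|\le\lambda$. So these requirements can be met for any fewer than $\rho$ sets $D$ at once. Hence $\operatorname{cov}(\mathcal N)\ge\rho$ and $\operatorname{non}(\mathcal N)\le\lambda^+$.

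Lemma 7.1 gives the values of $\operatorname{add}(\mathcal N)$, $\operatorname{cof}(\mathcal N)$ and $\mathfrak c$. This proves Proposition 8.1 and Theorem C. ∎
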